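\documentclass[12pt]{article}
\usepackage{a4,amsmath,amsthm,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lemma}[thm]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Tr}{\operatorname{Tr}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\e}{\varepsilon}
\newcommand{\cE}{\mathcal E}
\newcommand{\cN}{\mathcal N}
\newcommand{\cF}{\mathcal F}
\newcommand{\tp}{\widetilde\phi}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{THE FREE ENERGY OF HOT MATTER WITH HEAVY NUCLEI:
THE CORRECTIONS OF SCOTT AND KIRZHNITS}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle
\tableofcontents

\section{Introduction}

The standard description of hot, compressed matter made of heavy atoms is the
Thomas-Fermi theory at positive temperature of Feynman, Metropolis and
Teller~\cite{FMT}. For nuclear charges of order $Z$ it gives a free energy of
order $Z^{7/3}$ per nucleus. In equations of state it is usually supplemented
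by the gradient and exchange corrections of Kirzhnits~\cite{Kirzhnits} and
Kalitkin~\cite{Kalitkin}, which are of order $Z^{5/3}$; see the
review~\cite{KLS}. Between the two one expects Scott's term of order $Z^2$,
which was discussed at positive temperature by Segev and Gazit~\cite{SG}. The
derivations of these corrections are formal.

Narnhofer and Thirring~\cite{NT} proved that Thomas-Fermi theory at positive
temperature is exact to leading order. We know of no rigorous result beyond
that order for point nuclei. For the homogeneous electron gas the exchange term
was established by Seiringer~\cite{Seiringer}.

More is known about the ground state. The leading term is due to Lieb and
Simon~\cite{LS}. Scott's term was proved for atoms by Hughes~\cite{Hughes} and
by Siedentop and Weikard~\cite{SW}, and for molecules by Ivrii and
Sigal~\cite{IS}. The term of order $Z^{5/3}$ was derived for atoms by Fefferman
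and Seco~\cite{FS}; see \cite{Bach,GS} for its exchange part and \cite{Ivrii}
for molecules. For bulk matter, where the error has to be proportional to the
number of nuclei, Balodis~\cite{Balodis} carried the expansion as far as
Scott's term.

In this paper we prove the expansion of the free energy through order
$Z^{5/3}$. It holds for bulk matter, uniformly in the volume, and the nuclei
need not form a lattice.

Two things prevent us from deducing it from the results at zero temperature.
The correlation estimates of \cite{Bach,GS} are useful only if the one-body
density matrix is close to a projection, and at positive temperature it is not.
Moreover, the semiclassical expansion at fixed temperature breaks down far
outside the region of the strongly bound electrons, since close to a nucleus an
electron moves very fast. We deal with the first point by a transport
inequality, which compares particle numbers in disjoint regions with those in
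an arbitrary quasi-free state. For the second we use the exact spectral
function of hydrogen.

To state the result, let $\Lambda=\R^3/L\mathbb Z^3$, with distance $|x-y|$. Let
$w$ be the periodic Coulomb potential,
$-\Delta w=4\pi(\delta_0-L^{-3})$, $\int w=0$. Given $r_1,\dots,r_M\in\Lambda$
and $z_1,\dots,z_M>0$ we put
\[
 V(x)=\sum_{k=1}^M z_k\,w(x-r_k),\qquad d(x)=\min_k|x-r_k| .
\]
We place nuclei of charges $Zz_k$ at the points $Z^{-1/3}r_k$ of the torus
$Z^{-1/3}\Lambda$ and add $N=Z\sum_kz_k$ electrons, at the temperature
$\theta Z^{4/3}$. These are the Thomas-Fermi scales of length and energy, and
$N$ is assumed to be an integer. In atomic units the electronic Hamiltonian is
unitarily equivalent to $Z^{4/3}H_N$, where
\[
 H_N=\sum_{i=1}^N\bigl(-h^2\Delta_i-V(x_i)\bigr)+\frac1Z\sum_{i<j}w(x_i-x_j),
 \qquad h^2=\tfrac12Z^{-2/3},
\]
acts on $\bigwedge^NL^2(\Lambda;\mathbb C^2)$. The free energy is
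\[
 F=-\theta Z^{4/3}\log\Tr e^{-H_N/\theta}.
\]
The repulsion of the nuclei is a constant. We leave it out both here and in
Thomas-Fermi theory.

Let $f(t)=-\theta\log(1+e^{-t/\theta})$, so that $g=f'$ is the Fermi function.
The pressure and the density of the ideal Fermi gas at chemical potential $s$
are
\[
 P(s)=-2\int_{\R^3} f(\tfrac12p^2-s)\,\frac{dp}{(2\pi)^3},\qquad n(s)=P'(s).
\]
The Thomas-Fermi potential $\phi$ solves
\begin{equation}\label{eq:tf}
 -\Delta\phi=4\pi\Bigl(\sum_kz_k\delta_{r_k}-n(\phi)\Bigr)\quad\text{on }\Lambda .
\end{equation}
The Thomas-Fermi free energy $F^{\rm TF}$ is recalled in \eqref{eq:FTF}. The
Kirzhnits term is
\begin{equation}\label{eq:FK}
 F^{\rm K}=-\int_\Lambda\Bigl(\frac\pi6\,n(\phi)\,n'(\phi)+X(\phi)\Bigr)dx,
 \qquad X(s)=\pi\int_{-\infty}^sn'(t)^2\,dt .
\end{equation}

\begin{thm}[Scott and Kirzhnits corrections]\label{thm:main}
Let $0<a<1$ and assume that $L\ge10/a$, that $\theta,z_1,\dots,z_M\in[a,1/a]$,
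that $|r_k-r_l|\ge a$ for $k\ne l$, and that $d(x)\le1/a$ on $\Lambda$. For
every $\eta>0$ there are $C$ and $Z_0$, depending only on $a$ and $\eta$, such
that for $Z\ge Z_0$
\[
 \Bigl|F-Z^{7/3}F^{\rm TF}-\tfrac12Z^2\sum_{k=1}^Mz_k^2-Z^{5/3}F^{\rm K}\Bigr|
 \le CMZ^{14/9+\eta}.
\]
\end{thm}

The two inequalities are Lemmas~\ref{lm:lower} and~\ref{lm:upper}. Since the
constants do not depend on $L$, the thermodynamic limit may be taken before the
limit $Z\to\infty$. Note that Scott's term does not depend on the temperature.

If one puts $\theta=0$ in \eqref{eq:FK}, the second term becomes Dirac's
exchange energy and the first becomes $2/9$ of it, which is Schwinger's
correction. Our constants are not uniform as $\theta\to0$, however, and the
theorem says nothing about the ground state. We do not expect the exponent
$14/9$ to be optimal.

As in \cite{IS} we apply semiclassical estimates on the length scale $d(x)$, and
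as in Solovej and Spitzer~\cite{SS} we identify Scott's term by comparing with
the exact eigenvalue sum of hydrogen. The use of the relative entropy to control
the exchange term is due to Seiringer~\cite{Seiringer}. He localizes the relative
entropy in space. We replace this step by an argument of Marton~\cite{Marton},
carried over to quantum spin systems in \cite{DMTL}, which needs neither
translation invariance nor decay of correlations.

In Sect.~\ref{sec:prel} we collect known results and prove uniform estimates on
$\phi$. The transport inequality is in Sect.~\ref{sec:transport}.
Sect.~\ref{sec:local} contains local semiclassical estimates, which are applied
to the Thomas-Fermi potential in Sect.~\ref{sec:sctf}. The lower and upper
bounds on $F$ follow in Sect.~\ref{sec:proof}. Two lemmas, on hydrogen and on
localization, are proved in the appendices.

\section{Preliminaries}\label{sec:prel}

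We fix $0<\e<1/100$ and set
\begin{equation}\label{eq:par}
 \delta=h^{2/3-\e},\qquad \cE=h^{-2/3-4\e}.
\end{equation}
We shall determine $Z^{-4/3}F$ up to $O(M\cE)$. This proves
Theorem~\ref{thm:main}, since $\e$ is arbitrarily small and
$Z^{4/3}\cE\le CZ^{14/9+4\e/3}$. The constants $C$ and $c$ depend only on $a$ and
$\e$, and $h$ is small in terms of these. We write $\la t\ra=(1+|t|^2)^{1/2}$,
and $O(h^\infty)$ for a quantity that is $O(h^J)$ for every $J$. Our assumptions
imply $cL^3\le M\le CL^3$.

\subsection{Analytic tools}

For a function $G$ that decays rapidly at $+\infty$ and a potential $v$ let
\begin{align}
 \Phi_G(s)&=\int G(p^2-s)\frac{dp}{(2\pi)^3}
   =\frac1{4\pi^2}\int G(t)(t+s)_+^{1/2}\,dt,\label{eq:Phi}\\
 K_G[v]&=\frac1{12}\Phi_G''(v)\Delta v
   +\frac1{12}\operatorname{div}\bigl(\Phi_G''(v)\nabla v\bigr).\label{eq:K}
\end{align}
In particular,
\begin{equation}\label{eq:PhiP}
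 2h^{-3}\Phi_f=-ZP,\qquad 2h^{-3}\Phi_g=Zn .
\end{equation}

\begin{thm}[Semiclassics for smooth potentials]\label{thm:smooth}
Let $A=-\hbar^2\Delta-v$ on $\R^3$, where the real function $v$ ranges over a
bounded subset of $C_b^\infty(\R^3)$. The following holds uniformly in $v$.

{\rm(a)} For $G$ in a bounded set of Schwartz functions,
\begin{equation}\label{eq:WK}
 G(A)(0,0)=\hbar^{-3}\Phi_G(v(0))+\hbar^{-1}K_G[v](0)+O(1).
\end{equation}

{\rm(b)} Let $v(0)\ge c_0>0$ and $\chi\in C_0^\infty(-c_0/2,c_0/2)$. Let
$\beta_\hbar(t)=\hbar^{-1}\beta(t/\hbar)$, where $\widehat\beta$ is smooth, equals
$1$ near $0$, and is supported in a sufficiently small interval. Then there are
continuous functions $c_j$ of compact support, independent of $\hbar$, such that
\[
 \bigl(\chi(A)\beta_\hbar(A-\lambda)\bigr)(0,0)
 =\sum_{j=1}^3\hbar^{-j}c_j(\lambda)+O(1)\qquad\text{uniformly in }\lambda .
\]
\end{thm}

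Part (a) is the Wigner-Kirkwood expansion and comes from the
pseudo-differential functional calculus. Part (b) is the usual step towards the
pointwise Weyl law. It comes from the parametrix of the propagator for short
times, by stationary phase in the time and in $|p|$. See
\cite[Ch.~III--V]{Robert}, \cite[Ch.~8, 10, 12]{DS} and \cite{Ivrii}.

Next let $H$ be a Schr\"odinger operator on $L^2(\Lambda;\mathbb C^2)$ and let
$\Gamma_0$ be its grand canonical Gibbs state on Fock space at temperature
$\theta$. It is quasi-free, with one-body density matrix $\gamma_0=g(H)$. Let
$\Gamma$ be a state of finite kinetic energy that commutes with the particle
number $\cN$. We denote its one-body density matrix by $\gamma_\Gamma$ and its
entropy by $S(\Gamma)$. The relative entropy $S=S(\Gamma|\Gamma_0)$ is given by
\begin{equation}\label{eq:relent}
 \theta S=\Tr H\gamma_\Gamma-\theta S(\Gamma)-\Tr f(H).
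\end{equation}

\begin{thm}[Entropy inequalities]
For every one-body operator $0\le U\le1$,
\begin{equation}\label{eq:ent1}
 \Tr U\gamma_\Gamma\le S+2\Tr U\gamma_0 .
\end{equation}
Moreover,
\begin{equation}\label{eq:ent2}
 \Tr\,\la H\ra(\gamma_\Gamma-\gamma_0)^2\le CS .
\end{equation}
\end{thm}

By the Gibbs principle and the Golden-Thompson inequality the left side of
\eqref{eq:ent1} is at most $S+\log\det(1+\gamma_0(e^U-1))$, which gives
\eqref{eq:ent1}. Inequality \eqref{eq:ent2} is \cite[Lemma~1]{FHSS} combined with
the fact that quasi-free states maximize the entropy at given $\gamma_\Gamma$.

We write $B(u,s)$ for the ball with center $u$ and radius $s$, and define
\begin{equation}\label{eq:FdL}
 w_R(x-y)=\frac1\pi\int_0^R\frac{ds}{s^5}\int 1_{B(u,s)}(x)1_{B(u,s)}(y)\,du .
\end{equation}
On $\R^3$ we have $w_\infty(x)=1/|x|$ by \cite{FdL}. It follows that for $R\le1$
the function $w-w_R$ on $\Lambda$ is continuous, is bounded by $C/R$, and has
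non-negative Fourier coefficients at all non-zero frequencies.

To construct trial states with exactly $N$ particles we need the following.

\begin{thm}[Conditioned Bernoulli variables]\label{thm:bern}
Let $\lambda_1,\dots,\lambda_m\in(0,1)$ have the integer sum $N$. There is a
random subset $I\subset\{1,\dots,m\}$ with $N$ elements such that
$\mathbb P(i\in I)=\lambda_i$ and $\mathbb P(i,j\in I)\le\lambda_i\lambda_j$ for
$i\ne j$. Its entropy is at least $\sum_i\sigma(\lambda_i)-\log(C\sqrt N)$, where
$\sigma(\lambda)=-\lambda\log\lambda-(1-\lambda)\log(1-\lambda)$.
\end{thm}

Indeed, by \cite{CDL} there are independent Bernoulli variables, with means
$p_i$, that have the means $\lambda_i$ when conditioned on their sum being $N$.
The correlation bound is then Newton's inequality for the elementary symmetric
functions. Multiplying all $p_i/(1-p_i)$ by a constant we can arrange that
$\sum p_i=N$. Then $N$ is the most probable value of the sum~\cite{Darroch}, so
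its probability $q$ is at least $c/\sqrt N$ by Chebyshev's inequality. The entropy
equals $\log q-\sum_i[\lambda_i\log p_i+(1-\lambda_i)\log(1-p_i)]$, which is at
least $\log q+\sum_i\sigma(\lambda_i)$.

\subsection{Thomas-Fermi theory at positive temperature}

The function $n$ is positive and strictly increasing. It decays exponentially at
$-\infty$ and satisfies $|n^{(j)}(s)|\le C_j\la s\ra^{3/2-j}$. The functional
\[
 u\mapsto\frac1{8\pi}\int|\nabla u|^2+\int P(V+u)-L^{-3}\sum_kz_k\int u
\]
is strictly convex, and by Jensen's inequality coercive, on $H^1(\Lambda)$. Its
minimizer gives the solution $\phi=V+u$ of \eqref{eq:tf}. By elliptic regularity
$u$ is continuous, and smooth away from the nuclei. With $\rho=n(\phi)$ we have
$\int\rho=\sum z_k$ and
\begin{equation}\label{eq:mu}
 \phi=V-w*\rho+\mu
\end{equation}
for a constant $\mu$. Let $D(\rho)=\frac12\int\rho\,(w*\rho)$ and let $P^*$ be the
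Legendre transform of $P$. By \eqref{eq:mu}, $\rho$ minimizes the Thomas-Fermi
functional $\int P^*(\rho)-\int V\rho+D(\rho)$ among densities of the same mass.
The minimum is
\begin{equation}\label{eq:FTF}
 F^{\rm TF}=\mu\sum_kz_k-\int P(\phi)-D(\rho).
\end{equation}

\begin{thm}[Estimates on $\phi$]\label{thm:phi}
We have $\phi\ge-C$ and $|\partial^\alpha\phi|\le C_\alpha d^{-1-|\alpha|}$. For
$r=|x-r_k|\le a/4$,
\[
 \phi(x)=\frac{z_k}r+\mu_k+W_k(x),\qquad
 |\mu_k|\le C,\quad |W_k|+r|\nabla W_k|\le Cr^{1/2},
\]
where $\mu_k$ is a constant.
\end{thm}

\begin{proof}
Away from the nuclei $\Delta\phi=4\pi n(\phi)$. Let
$\phi_+=b+2\sum_kz_k\chi(x-r_k)/|x-r_k|$, where $\chi\ge0$ is a smooth cutoff that
equals $1$ near $0$ and is supported in $B(0,a/2)$. If the constant $b$ is large,
then $\Delta\phi_+\le C\le4\pi n(\phi_+)$ away from the nuclei. The difference
$\phi_+-\phi$ tends to $+\infty$ at the nuclei. It cannot have a negative minimum,
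because $n$ is strictly increasing. Thus $\phi\le C/d$ and $\rho\le Cd^{-3/2}$.

Next let $Y(x)=|x|^{-1}e^{-|x|^{1/2}}$, for which
$\Delta Y=\frac14(|x|^{-2}+|x|^{-5/2})e^{-|x|^{1/2}}$ when $x\ne0$. Put
$\phi_-=\frac a2\sum Y(x-r_k)-b$, where the sum includes the periodic images. Then
$\Delta\phi_-\ge cd^{-5/2}$ and $\phi_-\le C/d-b$. As $b\to\infty$ we have
$d^{5/2}n(C/d-b)\to0$, uniformly for $0<d\le1/a$. So
$\Delta\phi_-\ge4\pi n(\phi_-)$ for large $b$, and the same argument gives
$\phi\ge\phi_-\ge-C$.

In $B(r_k,a/2)$ the function $\phi-z_k/r+(\rho1_{B(r_k,a/2)})*|x|^{-1}$ is harmonic
and has bounded boundary values. The gradient of its last term is $O(r^{-1/2})$.
This gives the expansion near $r_k$.

Finally, fix $y$ and put $d=d(y)$. On $|\xi|\le1/2$ the function
$v(\xi)=d\,\phi(y+d\xi)$ is bounded and solves $\Delta v=4\pi d^3n(v/d)$. If $d$ is
small, then $v\ge c$. In all cases the nonlinearity has uniformly bounded
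derivatives on the range of $v$, so interior elliptic estimates bound the
derivatives of $v$ at $0$.
\end{proof}

The function $X$ in \eqref{eq:FK} is the modulus of the exchange energy density of
the ideal gas. That is, with
$\check g_s(x)=(2\pi)^{-3}\int g(\frac12p^2-s)e^{ipx}dp$,
\begin{equation}\label{eq:X}
 X(s)=\int_{\R^3}\frac{\check g_s(x)^2}{|x|}\,dx .
\end{equation}
To check this known formula, put $b=\partial_s\check g_s$. An integration by parts
in $p$ gives $x\check g_s=-\nabla b$. The derivative of the right side of
\eqref{eq:X} is therefore
$-8\pi\int_0^\infty b\,\partial_rb\,dr=4\pi b(0)^2=\pi n'(s)^2$.

\section{A transport inequality for fermions}\label{sec:transport}

Let $\Gamma$, $\Gamma_0$ and $S$ be as in \eqref{eq:relent}. Let $e_1,e_2,\dots$ be
an orthonormal basis of eigenfunctions of $H$, and $a_i=a(e_i)$ the annihilation
operators. The number of particles in a set $B\subset\Lambda$ is denoted by
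$\cN_B$.

\begin{thm}[Transport inequality]\label{thm:transport}
Let $B_1,\dots,B_J$ be disjoint, and let $A=\sum_j\varphi_j(\cN_{B_j})$ with real
functions satisfying $|\varphi_j(m+1)-\varphi_j(m)|\le1$ for all integers
$m\ge0$. Let $\nu\ge1$ and $\cN_>=\sum_{i>\nu}a_i^*a_i$. Then, with a universal
constant $C$,
\[
 \bigl|\la A\ra_\Gamma-\la A\ra_{\Gamma_0}\bigr|\le C\sqrt{\nu S}
 +2\sum_{\omega=\Gamma,\Gamma_0}\sqrt{\la\cN\ra_\omega\la\cN_>\ra_\omega}\,.
\]
\end{thm}

\begin{proof}
The point is that $A$ depends only weakly on any single mode, however extended
that mode is. Let $T_j=\varphi_j(\cN_{B_j}+1)-\varphi_j(\cN_{B_j})$. For a unit
vector $e$ we have
\[
 b:=[a(e),A]=\sum_jb_j,\qquad b_j=T_j\,a(1_{B_j}e).
\]
The $b_j$ are odd operators localized in disjoint sets. Hence $b_j$ and $b_k^*$
anticommute for $j\ne k$, and
\begin{equation}\label{eq:comm}
 \|b\|^2\le\|b^*b+bb^*\|\le2\sum_j\|1_{B_j}e\|^2\le2 .
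\end{equation}
Since $\|T_j\|\le1$, Parseval's identity also gives
$\sum_i[a_i,A]^*[a_i,A]\le\cN$.

We first empty the modes $i>\nu$. Let $\omega$ be $\Gamma$ or $\Gamma_0$ and solve
\[
 \partial_t\omega_t=\sum_{i>\nu}a_i\omega_ta_i^*
 -\tfrac12(\cN_>\omega_t+\omega_t\cN_>),\qquad\omega_0=\omega .
\]
The generator is bounded on states with a bounded number of particles, so this
can be done sector by sector. We have
$\la\cN_>\ra_{\omega_t}=e^{-t}\la\cN_>\ra_\omega$, and the restriction of $\omega_t$
to the first $\nu$ modes does not change. Thus $\omega_t$ converges to the product
of this restriction with the vacuum of the other modes. By the Cauchy-Schwarz
inequality,
\[
 \bigl|\partial_t\la A\ra_{\omega_t}\bigr|
 =\Bigl|\operatorname{Re}\sum_{i>\nu}\la a_i^*[a_i,A]\ra_{\omega_t}\Bigr|
 \le e^{-t/2}\sqrt{\la\cN_>\ra_\omega\la\cN\ra_\omega}\,.
\]
Integrating in $t$ gives the last term in the theorem.

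It remains to compare the two limits. Let $\Gamma^{(i)}$ be the restriction of
$\Gamma$ to the first $i$ modes, and $\tau_i$ the restriction of $\Gamma_0$ to the
mode $i$. The state $\Gamma_0$ is the product of the $\tau_i$, so the difference of
the limits is $\sum_{i\le\nu}Q_i$, where
\[
 Q_i=\bigl(\Gamma^{(i)}-\Gamma^{(i-1)}\otimes\tau_i\bigr)\otimes\tau_{i+1}\otimes
 \dots\otimes\tau_\nu\otimes\text{vacuum}.
\]
Consider the unitaries $c_i=a_i+a_i^*$ and $c_i'=\mathrm i(a_i-a_i^*)$. The first
factor of $Q_i$ is an even polynomial in the $c_j,c_j'$ with $j\le i$. Its partial
trace over the mode $i$ vanishes, so each of its monomials contains $c_i$ or
$c_i'$. The average of $UQ_iU^*$ over $U\in\{1,c_i,c_i',c_ic_i'\}$ is therefore
zero. By \eqref{eq:comm} we have $\|A-U^*AU\|\le C$ for these $U$. With Pinsker's
inequality we obtain
\[
 |\Tr AQ_i|\le C\|Q_i\|_1\le C\sqrt{S_i},\qquad
 S_i=S\bigl(\Gamma^{(i)}\big|\Gamma^{(i-1)}\otimes\tau_i\bigr).
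\]
Finally,
$\sum_{i\le\nu}S_i=S(\Gamma^{(\nu)}|\tau_1\otimes\dots\otimes\tau_\nu)\le S$ by the
monotonicity of the relative entropy. Hence $\sum_{i\le\nu}\sqrt{S_i}\le\sqrt{\nu S}$.
\end{proof}

\section{Local semiclassical estimates}\label{sec:local}

In this section and the next there is no spin. We call a real potential $v$ on
$\Lambda$ or on $\R^3$ \emph{admissible} if $|v|\le C(1+1/d_0)$, where $d_0$ is the
distance to some set of points with mutual distances at least $a$. Let
$H_v=-h^2\Delta-v$. Hardy's inequality gives
$\|vu\|\le\frac12\|h^2\Delta u\|+Ch^{-2}\|u\|$. With Sobolev's inequality we get
\begin{equation}\label{eq:crude}
 H_v\ge-Ch^{-2},\qquad
 \|(H_v-E)^{-1}\delta_x\|_2\le Ch^{-C}\frac{\la E\ra}{|\Im E|}.
\end{equation}

For $0<\ell\le C$ we write $G\in\cF_\ell$ if, for all $j$ and $m$,
\[
 |G^{(j)}(t)|\le C_j\la t\ra^{-j}\la\ell t\ra\quad(t\le0),\qquad
 |G^{(j)}(t)|\le C_{j,m}\la t\ra^{-j}\la\ell t\ra^{-m}\quad(t\ge0).
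\]
Examples are $g$, $g'$ and $\ell f$. Estimates for such $G$ depend only on the
constants $C_j$ and $C_{j,m}$.

The first lemma, proved in Appendix~\ref{app:loc}, explains the choice of $\delta$.
At distance $\ell$ from a nucleus an electron has speed $\ell^{-1/2}$. During the
thermal time $h$ it travels much less than $\ell$, provided that $\ell\gg h^{2/3}$.

\begin{lemma}[Localization]\label{lm:loc}
Let $\delta/4\le\ell\le1/a$ and $G\in\cF_\ell$. Let $v_1,v_2$ be admissible
potentials that agree on a ball $B(x_0,2\ell)$, which we identify with a ball in
$\R^3$. Assume that they are bounded by $C/\ell$ on
$B(x_0,2\ell)\setminus B(x_0,\ell)$. Then
\[
 G(H_{v_1})(x,y)-G(H_{v_2})(x,y)=O(h^\infty)\qquad\text{for }x,y\in B(x_0,\ell).
\]
\end{lemma}

\begin{thm}[Local semiclassics]\label{thm:local}
Let $v$ be admissible and $\delta\le d\le2/a$. Assume that
$|\partial^\alpha v|\le C_\alpha d^{-1-|\alpha|}$ on $B(y,3d/4)$ and that
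$v(y)\ge c/d-C$. Then for $G\in\cF_d$
\begin{equation}\label{eq:local}
 G(H_v)(y,y)=h^{-3}\Phi_G(v(y))+h^{-1}K_G[v](y)+O(d^{-3}).
\end{equation}
The last two terms are $O(h^{-1}d^{-5/2})$. Moreover, let $\gamma_y$ be the operator
$g(-h^2\Delta-v(y))$ on $L^2(\R^3)$. Then
\begin{equation}\label{eq:frozen}
 \|g(H_v)(\cdot,y)-\gamma_y(\cdot,y)\|_{L^2(B(y,d/4))}\le Ch^{-1/2}d^{-11/4}.
\end{equation}
\end{thm}

\begin{proof}
We multiply $v-v(y)$ by a smooth cutoff that equals $1$ on $B(y,d/2)$ and is
supported in $B(y,3d/4)$. By Lemma~\ref{lm:loc} we may thus assume that $v$ is
defined on $\R^3$ and satisfies the derivative bounds everywhere.

The substitution $x=y+d\xi$ turns $dH_v$ into an operator $A$ as in
Theorem~\ref{thm:smooth}, with $\hbar=hd^{-1/2}$. We have
$G(H_v)(y,y)=d^{-3}G_d(A)(0,0)$, where $G_d(t)=G(t/d)$, and we may cut off $G_d$
below the spectrum of $A$. We have to prove \eqref{eq:WK} for $G_d$. If $d$ is
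bounded below, this is Theorem~\ref{thm:smooth}(a).

If $d$ is small, then $d\,v(y)\ge c_0>0$. Take $\chi\ge0$ as in
Theorem~\ref{thm:smooth}(b) and equal to $1$ near $0$. Write $G_d=G_1+G_2$, where
$G_1$ is supported in $\{\chi=1\}$ and $G_2$ lies in a bounded set of Schwartz
functions. Part (a) applies to $G_2$. For $G_1$ we have
$|G_1^{(j)}|\le C_jd^{-j}$ and $\hbar/d\le h^{3\e/2}$. All moments of $\beta$ of
positive order vanish, so Taylor's formula gives
$\|G_1-G_1*\beta_\hbar\|_\infty=O(h^\infty)$. Since $\chi(A)(0,0)=O(\hbar^{-3})$,
part (b) yields
\[
 G_1(A)(0,0)=\sum_{j=1}^3\hbar^{-j}\int G_1c_j+O(1).
\]
The same formula holds for any fixed smooth function supported in $\{\chi=1\}$. So
does \eqref{eq:WK}, and therefore the coefficients in the two formulas agree. This
proves \eqref{eq:local}. By \eqref{eq:Phi} the derivatives of $\Phi_{G_1}$ at
$d\,v(y)$ are bounded by $C\|G_1\|_\infty$, which gives the bound on $K_G$.

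For \eqref{eq:frozen} we use $g(t)=\frac12-\theta\sum_\omega(t-\mathrm i\omega)^{-1}$,
summed symmetrically over $\omega\in\pi\theta(2\mathbb Z+1)$. The resolvent of
$-h^2\Delta-v(y)$ at $\mathrm i\omega$ has the kernel
$e^{\mathrm ik|x-y|/h}/(4\pi h^2|x-y|)$, where $k^2=v(y)+\mathrm i\omega$ and
\[
 \Im k\ge\frac{|\omega|}{2|k|}\ge c\,(d|\omega|)^{1/2}.
\]
We have $|v(x)-v(y)|\le Cd^{-2}|x-y|$. By the resolvent identity the left side of
\eqref{eq:frozen} is at most
\[
 C\sum_\omega|\omega|^{-1}d^{-2}h^{-2}\Bigl(\frac h{\Im k}\Bigr)^{3/2}
 \le Ch^{-1/2}d^{-11/4}.\qedhere
\]
\end{proof}

At distances less than $\delta$ from a nucleus we use the hydrogen operator
$H^{\rm C}=-h^2\Delta-z/|x|$ on $\R^3$, with $a\le z\le1/a$. Let $e(x,\lambda)$ be
the diagonal of the kernel of $1_{(-\infty,\lambda]}(H^{\rm C})$. The next lemma is
proved in Appendix~\ref{app:hyd}.

\begin{lemma}[Spectral function of hydrogen]\label{lm:hyd}
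For $r=|x|\le\delta$ and $\lambda\le z/(2\delta)$ we have
$e(x,\lambda)\le Ch^{-3}r^{-3/2}$ and
\[
 \Bigl|e(x,\lambda)-\frac{(\lambda+z/r)_+^{3/2}}{6\pi^2h^3}\Bigr|
 \le Ch^{-1}r^{-5/2}+Ch^{-3}r^{-3/2}\min\{1,\lambda^2r^2\}.
\]
\end{lemma}

Suppose that $G'$ is a Schwartz function and $G(+\infty)=0$. We insert the lemma
into $G(H^{\rm C})(x,x)=-\int G'(\lambda)e(x,\lambda)\,d\lambda$. For
$\lambda>z/(2\delta)$ we use $e(x,\lambda)\le Ch^{-C}\la\lambda\ra^2$, which follows
from \eqref{eq:crude}. We find for $r\le\delta$ that
$|G(H^{\rm C})(x,x)|\le Ch^{-3}r^{-3/2}$ and
\begin{equation}\label{eq:hydG}
 \bigl|G(H^{\rm C})(x,x)-h^{-3}\Phi_G(z/r)\bigr|
 \le C\bigl(h^{-1}r^{-5/2}+h^{-3}r^{1/2}\bigr)\le Ch^{-1-3\e}r^{-5/2}.
\end{equation}

\begin{lemma}[The contribution of a nucleus]\label{lm:core}
For $|\mu_0|\le C$,
\begin{multline*}
 \int_{|x|<\delta}\Bigl[f(H^{\rm C}-\mu_0)(x,x)
 -h^{-3}\Phi_f\Bigl(\frac z{|x|}+\mu_0\Bigr)\Bigr]dx\\
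 =\frac{z^2}{8h^2}-\frac{\pi z}{3h}\Phi_f''\Bigl(\frac z\delta+\mu_0\Bigr)+O(\cE).
\end{multline*}
\end{lemma}

\begin{proof}
Let $f_1$ be smooth, with $f_1=0$ on $[-1,\infty)$ and $f_1'=1$ on $(-\infty,-2]$.
We first prove the statement for $f_1$ and $\mu_0=0$. The function
$q(s)=s^2f_1(-z^2/4s^2)$ is even, smooth and compactly supported, and
$q(0)=-z^2/4$. The eigenvalue $-z^2/(4h^2m^2)$ of $H^{\rm C}$ has multiplicity
$m^2$. Poisson's summation formula therefore gives
\[
 \Tr f_1(H^{\rm C})=h^{-2}\sum_{m\ge1}q(hm)
 =h^{-3}\int_0^\infty q(s)\,ds+\frac{z^2}{8h^2}+O(h^\infty).
\]
The set $\{p^2-z/|x|<-z^2/4s^2\}$ in phase space has volume $(2\pi)^3s^3/3$. Hence
$\int_0^\infty q\,ds=\int\Phi_{f_1}(z/|x|)\,dx$.

We now subtract the region $|x|>\delta$. For $|x|\ge2z$ the function
$\Phi_{f_1}(z/|x|)$ vanishes. By Agmon's estimate the $O(h^{-3})$ eigenfunctions
with energy below $-1$ are $O(h^\infty)$ in $L^2$ of this region. For
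$\delta\le|x|\le2z$ we apply \eqref{eq:local} to $|x|f_1\in\cF_{|x|}$. The remainders
are $O(|x|^{-4})$ and integrate to $O(\delta^{-1})$. Since $\Delta(z/|x|)=0$, the
divergence theorem gives
\[
 \int_{|x|>\delta}K_{f_1}[z/|x|]\,dx=\frac{\pi z}3\,\Phi_{f_1}''(z/\delta).
\]
This proves the statement for $f_1$.

Estimate \eqref{eq:hydG} applies to $G=f(\cdot-\mu_0)-f_1$. So passing from $f_1$ to
$f(\cdot-\mu_0)$ changes the left side by $O(h^{-1-3\e}\delta^{1/2})=O(\cE)$. Both
$f''$ and $f_1''$ are Schwartz functions with integral $-1$. Thus, by
\eqref{eq:Phi}, both $\Phi_f''(s+\mu_0)$ and $\Phi_{f_1}''(s)$ equal
$-s^{1/2}/4\pi^2+O(s^{-1/2})$ for large $s$. The right side therefore changes by
$O(h^{-1}\delta^{1/2})=O(\cE)$.
\end{proof}

\section{The ideal gas in the Thomas-Fermi potential}\label{sec:sctf}

We modify $\phi$ so that it is a Coulomb potential plus a constant close to each
nucleus. Let $0\le\chi\le1$ be smooth, with $\chi(t)=1$ for $t\le2$ and $\chi(t)=0$
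for $t\ge3$. With $W_k$ from Theorem~\ref{thm:phi} we define
\[
 W=\sum_k\chi(|x-r_k|/\delta)\,W_k,\qquad\tp=\phi-W,\qquad
 H=-h^2\Delta-\tp,\qquad\gamma=g(H).
\]
Then $|W|\le Cd^{1/2}$, and $W$ is supported in $\{d\le3\delta\}$. Away from the
nuclei $|\Delta\tp|\le Cd^{-3/2}$. Theorem~\ref{thm:local} applies to $\tp$ at every
point $y$ with $d=d(y)\ge\delta$. On $B(r_k,\delta)$, Lemma~\ref{lm:loc} allows us to
replace $H$ by $H^{\rm C}-\mu_k$, centered at $r_k$ and with $z=z_k$.

\begin{thm}[One-body asymptotics]\label{thm:one}
The density satisfies $\gamma(x,x)\le Ch^{-3}d^{-3/2}$ and
\begin{equation}\label{eq:dens}
 |2\gamma(x,x)-Z\rho(x)|\le Ch^{-3/2-3\e}d(x)^{-9/4}.
\end{equation}
Moreover,
\begin{multline}\label{eq:trace}
 2\Tr f(H)-2\Tr W\gamma=-Z\int P(\phi)+\frac12Z^{2/3}\sum_kz_k^2\\
 -\frac\pi6Z^{1/3}\int n(\phi)n'(\phi)+O(M\cE),
\end{multline}
\begin{equation}\label{eq:exch}
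 \mathcal X:=\frac1Z\iint\frac{|\gamma(x,y)|^2}{|x-y|}\,dx\,dy
 =Z^{1/3}\int X(\phi)+O(Mh^{-1/2}),
\end{equation}
and, with $\Pi=1_{(-\infty,h^{-\e}]}(H)$,
\begin{equation}\label{eq:W2}
 \Tr W^2\,\Pi\la H\ra^{-1}\le CM\cE .
\end{equation}
\end{thm}

\begin{proof}
\emph{The density.} We use \eqref{eq:local} where $d\ge\delta$ and \eqref{eq:hydG}
where $d\le\delta$. In view of \eqref{eq:PhiP} they give
$\gamma(x,x)\le Ch^{-3}d^{-3/2}$ and
\begin{equation}\label{eq:dens2}
 |2\gamma(x,x)-Zn(\tp)|\le C\min\{h^{-1-3\e}d^{-5/2},\,h^{-3}d^{-3/2}\}.
\end{equation}
The geometric mean of these two bounds with weights $3/4$ and $1/4$ is at most the
right side of \eqref{eq:dens}. The same is true of
$Z|n(\tp)-n(\phi)|\le Ch^{-3}1_{\{d\le3\delta\}}$.

\emph{The trace.} Over the balls $B(r_k,\delta)$ we integrate $f(H)(x,x)$ with
Lemma~\ref{lm:core}. Outside them we apply \eqref{eq:local} to $d\cdot f\in\cF_d$.
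The remainders integrate to $O(M/\delta)$. The divergence in \eqref{eq:K} produces
the boundary terms $\frac{\pi z_k}{3h}\Phi_f''(z_k/\delta+\mu_k)$, which cancel those
of Lemma~\ref{lm:core}. Hence
\[
 \Tr f(H)=h^{-3}\int\Phi_f(\tp)+\sum_k\frac{z_k^2}{8h^2}
 +\frac1{12h}\int_{d>\delta}\Phi_f''(\tp)\Delta\tp+O(M\cE).
\]
The last integrand is $O(d^{-2})$, and it equals $4\pi\Phi_f''(\phi)n(\phi)$ where
$d>3\delta$. So the last integral is $4\pi\int\Phi_f''(\phi)n(\phi)+O(M\delta)$.
Next, \eqref{eq:dens2} gives
\[
 2\Tr W\gamma=Z\int Wn(\tp)+O(Mh^{-1-3\e}\delta).
\]
By Taylor's formula,
\[
 Z\int\bigl|P(\phi)-P(\tp)-Wn(\tp)\bigr|\le CZ\int W^2d^{-1/2}
 \le CMh^{-3}\delta^{7/2}\le CM\cE .
\]
Together with \eqref{eq:PhiP} and $h^2=\frac12Z^{-2/3}$ this proves
\eqref{eq:trace}.

\emph{The exchange energy.} Fix $y$, and let $d=d(y)$ and $\ell=hd^{1/2}$. We have
\begin{gather*}
 \int|\gamma(x,y)|^2dx\le\gamma(y,y)\le C\ell^{-3},\\
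 |\gamma(x,y)|^2\le\gamma(x,x)\gamma(y,y)\le C\ell^{-3}h^{-3}d(x)^{-3/2}.
\end{gather*}
We use the first bound for $|x-y|>\ell$ and the second for $|x-y|<\ell$, and obtain
\[
 I(y):=\int\frac{|\gamma(x,y)|^2}{|x-y|}\,dx\le C\ell^{-4}.
\]
The same bound holds for $I_0(y):=Z^{4/3}X(\phi(y))$.

Now let $d\ge h^{1/2}$, so that $\tp(y)=\phi(y)$. By \eqref{eq:X}, $I_0(y)$ is the
integral $I(y)$ formed with the operator $\gamma_y$ of Theorem~\ref{thm:local}. The
region $|x-y|>d/4$ contributes at most $C\ell^{-3}/d$ to $I$ and to $I_0$. On
$B(y,d/4)$ we split again at $|x-y|=\ell$ and find that
$(|\gamma(x,y)|+|\gamma_y(x,y)|)/|x-y|$ has $L^2$ norm at most $C\ell^{-5/2}$. By
\eqref{eq:frozen} and the Cauchy-Schwarz inequality, $|I-I_0|\le Chd^{-2}\ell^{-4}$.
Therefore
\[
 \frac1Z\int|I-I_0|\le\frac Ch\int d^{-2}\min\{1,hd^{-2}\}\le CMh^{-1/2}.
\]

\emph{Proof of \eqref{eq:W2}.} Let $G(t)=\la t\ra^{-1}\chi(h^\e t)$. Then
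$\Pi\la H\ra^{-1}\le G(H)$, $G\in\cF_\delta$ and $|G'(t)|\le C\la t\ra^{-2}$. Where
$d\le3\delta$ we have $\Phi_G(\tp)\le Cd^{-1/2}|\log d|$. Note also that
$\int\la t\ra^{-2}\min\{1,t^2d^2\}dt\le Cd$. Theorem~\ref{thm:local} and
Lemma~\ref{lm:hyd} thus give
\[
 G(H)(x,x)\le Ch^{-3}d^{-1/2}|\log d|+Ch^{-1}d^{-5/2}\qquad(d\le3\delta).
\]
Integrating against $W^2$ we get at most
$CM(h^{-3}\delta^{7/2}|\log h|+h^{-1}\delta^{3/2})\le CM\cE$.
\end{proof}

We also need a rough count of states. Neumann bracketing into cubes of side of
order one and the Cwikel-Lieb-Rozenblum bound show that $H$ has at most
$CMh^{-3}\la\lambda\ra^{3/2}$ eigenvalues below $\lambda$. In particular,
\begin{equation}\label{eq:count}
 \Tr\Pi\le CMh^{-3-2\e},\qquad\Tr(1-\Pi)\gamma=O(Mh^\infty).
\end{equation}

\section{Proof of the expansion of the free energy}\label{sec:proof}

Let $H$ be as in Sect.~\ref{sec:sctf}. By \eqref{eq:mu},
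\begin{equation}\label{eq:split}
 H_N=\sum_{i=1}^N\bigl(H_i-W(x_i)\bigr)+\mu N-ZD(\rho)+\mathcal Q,
\end{equation}
where
\[
 \mathcal Q=\frac1{2Z}\iint_{x\ne y}w(x-y)\,d\kappa(x)\,d\kappa(y),\qquad
 \kappa=\sum_{i=1}^N\delta_{x_i}-Z\rho .
\]
We put
\[
 F_0=2\Tr f(H)-2\Tr W\gamma+\mu N-ZD(\rho)-\mathcal X .
\]
According to \eqref{eq:FTF}, \eqref{eq:trace} and \eqref{eq:exch},
\[
 F_0=ZF^{\rm TF}+\tfrac12Z^{2/3}\sum_kz_k^2+Z^{1/3}F^{\rm K}+O(M\cE).
\]
Theorem~\ref{thm:main} therefore follows from the next two lemmas.

\begin{lemma}[Lower bound]\label{lm:lower}
We have $Z^{-4/3}F\ge F_0-CM\cE$.
\end{lemma}

\begin{proof}
Let $\Gamma$ be the Gibbs state of $H_N$, regarded as a state on Fock space. Let
$\Gamma_0$ be the quasi-free state with $\gamma_0=\gamma\otimes1_{\mathbb C^2}$, and
$S=S(\Gamma|\Gamma_0)$. By \eqref{eq:relent} and \eqref{eq:split},
\begin{equation}\label{eq:low0}
 Z^{-4/3}F=F_0+\theta S-\Tr W(\gamma_\Gamma-\gamma_0)
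 +\la\mathcal Q\ra_\Gamma+\mathcal X .
\end{equation}
We take for $\cN_>$ the number of particles in the range of $1-\Pi$. By
\eqref{eq:ent1} and \eqref{eq:count},
\begin{equation}\label{eq:tail}
 \la\cN_>\ra_\Gamma+\la\cN_>\ra_{\Gamma_0}\le S+O(Mh^\infty).
\end{equation}
Write $W=W\Pi+\Pi W(1-\Pi)+(1-\Pi)W(1-\Pi)$. For the first two terms we use the
Cauchy-Schwarz inequality with \eqref{eq:ent2} and \eqref{eq:W2}. For the third we
use \eqref{eq:tail}. The result is
\begin{equation}\label{eq:low1}
 |\Tr W(\gamma_\Gamma-\gamma_0)|\le C\sqrt{M\cE S}+C\delta^{1/2}S+CM .
\end{equation}

We turn to $\mathcal Q$. Let $R=h^{2/3}$ and $s_0=h^{6/5}$. The measure $\kappa$ has
total mass zero, so its energy with the kernel $w-w_R$ is non-negative when the
diagonal is included. The diagonal contributes at most $CN/(ZR)\le CM\cE$. By
\eqref{eq:FdL},
\[
 \mathcal Q\ge\frac1{2\pi Z}\int_0^R\frac{ds}{s^5}\int_\Lambda
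 \bigl[(\cN_B-m_B)^2-\cN_B\bigr]du-CM\cE,
\]
where $B=B(u,s)$ and $m_B=Z\int_B\rho$.

For $s<s_0$ we bound the bracket below by $-2m_B\cN_B$. These radii then contribute
at least $-\sum_iU(x_i)$, where
\[
 0\le U=w_{s_0}*\rho\le Cs_0^2\max\{s_0,d\}^{-3/2}.
\]
By \eqref{eq:ent1}, applied to $U/\|U\|_\infty$,
\begin{equation}\label{eq:low2}
 \Tr U\gamma_\Gamma\le Cs_0^{1/2}S+CMh^{-3}s_0^2|\log h|\le Cs_0^{1/2}S+CM\cE .
\end{equation}

For $s_0\le s\le R$ we bound the bracket below by $\varphi_B(\cN_B)$, where
\[
 \varphi_B(m)=\min\{(m-m_B)^2,\,b_s^2\}-m,\qquad b_s=h^{-3/2-4\e}s^{3/4}\ge h^{-1/2}.
\]
Denote the resulting integral by $\mathcal Q'$. We first compute its expectation in
$\Gamma_0$. In this state $\cN_B$ is a sum of independent Bernoulli variables, whose
means are the eigenvalues of $1_B\gamma_01_B$. Let $\overline m$ be its mean. By
Theorem~\ref{thm:one},
\[
 \overline m\le Ch^{-3}s^{3/2}=Ch^{8\e}b_s^2,\qquad|\overline m-m_B|\le Ch^\e b_s .
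\]
By Bernstein's inequality, $|\cN_B-\overline m|>t$ has probability at most
$2\exp(-t^2/(2\overline m+t))$. The truncation in $\varphi_B$ thus changes the
expectation by $O(h^\infty)$, and
\[
 \la\varphi_B(\cN_B)\ra_{\Gamma_0}+O(h^\infty)\ge\operatorname{Var}\cN_B-\overline m
 =-2\iint_{B\times B}|\gamma(x,y)|^2 .
\]
Since $w_R(x)\le1/|x|$, we conclude that
\begin{equation}\label{eq:low3}
 \la\mathcal Q'\ra_{\Gamma_0}\ge-\mathcal X-CM .
\end{equation}

To pass from $\Gamma_0$ to $\Gamma$, choose $\ell\in[2s,4s]$ such that $L/\ell$ is an
integer. We write the $u$-integral as an integral over $[0,\ell]^3$ of a sum over the
lattice $\ell\mathbb Z^3/L\mathbb Z^3$. The balls in each such sum are disjoint, and
$\varphi_B$ has Lipschitz constant at most $3b_s$. We apply
Theorem~\ref{thm:transport} with $\nu=2\Tr\Pi$. By \eqref{eq:count} and
\eqref{eq:tail},
\begin{align}
 \bigl|\la\mathcal Q'\ra_\Gamma-\la\mathcal Q'\ra_{\Gamma_0}\bigr|
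 &\le\frac CZ\int_{s_0}^R\frac{b_s}{s^2}\,ds\;\sqrt{Mh^{-3-2\e}(S+M)}\nonumber\\
 &\le C\sqrt{Mh^{-3/5-10\e}(S+M)}\le C\sqrt{M\cE(S+M)} .\label{eq:low4}
\end{align}
In the last step we used $\e<1/100$. We insert \eqref{eq:low1}--\eqref{eq:low4} into
\eqref{eq:low0} and find, for small $h$,
\[
 Z^{-4/3}F\ge F_0+\tfrac12\theta S-C\sqrt{M\cE S}-CM\cE\ge F_0-CM\cE .\qedhere
\]
\end{proof}

\begin{lemma}[Upper bound]\label{lm:upper}
We have $Z^{-4/3}F\le F_0+CM\cE$.
\end{lemma}

\begin{proof}
Choose $C_0\ge0$ such that $w_+:=w+C_0\ge1/|x|$. Let $0\le\gamma'\le1$ be an operator
on $L^2(\Lambda)$ with finite kinetic energy, with all eigenvalues less than $1$, and
with $2\Tr\gamma'=N$. Let $\rho'(x)=2\gamma'(x,x)$. We claim that
\begin{align}
 Z^{-4/3}F\le{}&2\Tr\bigl[H\gamma'-\theta\sigma(\gamma')\bigr]-\int W\rho'
 +\mu N-ZD(\rho)+\frac1ZD(\rho'-Z\rho)\nonumber\\
 &-\frac1Z\iint|\gamma'(x,y)|^2w_+(x-y)+CM|\log h| .\label{eq:HF}
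\end{align}

Suppose first that $\gamma'$ has finite rank. We apply Theorem~\ref{thm:bern} to the
non-zero eigenvalues of $\gamma'\otimes1_{\mathbb C^2}$. As a trial state in the Gibbs
principle we take the corresponding mixture of Slater determinants of
eigenfunctions. Its one-body density matrix is $\gamma'\otimes1_{\mathbb C^2}$. Since
$w_+\ge0$, the correlation bound shows that the expectation of
$\sum_{i<j}w_+(x_i-x_j)$ is at most
\[
 D(\rho')+\tfrac12C_0N^2-\iint|\gamma'(x,y)|^2w_+(x-y).
\]
Subtracting $\frac12C_0N(N-1)$ and using \eqref{eq:mu} we obtain \eqref{eq:HF}, because
$N/Z+\log(C\sqrt N)\le CM|\log h|$. For general $\gamma'$ we keep finitely many
eigenvalues, add the missing trace to one of them, and pass to the limit.

We cannot take $\gamma'=\gamma$. Its trace is slightly wrong, and in a large volume
even a small excess charge per cell may have a large Coulomb energy. We therefore make
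every cell neutral. Divide $\Lambda$ into equal cubes of side between $1$ and $2$. Let
$\psi_j\ge0$ be a smooth partition of unity, with $\psi_j$ supported in the double
$\Omega_j$ of the $j$-th cube and equal to $1$ on its middle third. The middle third
contains a ball of radius $c$ on which $d\ge c$. Let $\zeta_j$ be a translate of a
fixed non-zero smooth real function, supported in this ball. By \eqref{eq:dens},
\[
 q_j:=\int\psi_j(x)\bigl(2\gamma(x,x)-Z\rho(x)\bigr)dx=O(h^{-3/2-3\e}).
\]

Let $g_0=g$ and $g_\pm(t)=g(t\mp h)$. The functions $\pm(g_\pm-g)$ lie between $ch|g'|$
and $Ch|g'|$. Since $\phi\ge-C$, \eqref{eq:local} applied to $g'$ gives
\[
 ch^{-2}\le\pm\bigl(g_\pm(H)-g(H)\bigr)(x,x)\le Ch^{-2}\qquad\text{where }d\ge c.
\]
We define
\[
 \gamma'=\sum_{\alpha=0,\pm}\chi_\alpha\,g_\alpha(H)\,\chi_\alpha,\qquad
 \chi_\pm=\sum_{j:\,\mp q_j>0}u_j^{1/2}\zeta_j,\qquad
 \chi_0=(1-\chi_+^2-\chi_-^2)^{1/2}.
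\]
The numbers $u_j\ge0$ are chosen so that $\int\psi_j(\rho'-Z\rho)=0$ for all $j$. Each
of these conditions is a linear equation for $u_j$ alone, and its solution satisfies
$u_j\le Ch^{1/2-3\e}$. The operator $\gamma'$ is allowed in \eqref{eq:HF}, and we
estimate the terms there one by one.

The density $\rho'$ obeys \eqref{eq:dens} in place of $2\gamma(x,x)$. Hence the norm of
$\rho'-Z\rho$ in $L^{6/5}(\Omega_j)$ is $O(h^{-3/2-3\e})$. Let $v\in H^1(\Lambda)$ have
the mean $v_j$ over $\Omega_j$. The Sobolev-Poincar\'e inequality gives
\[
 \Bigl|\int(\rho'-Z\rho)v\Bigr|=\Bigl|\sum_j\int\psi_j(\rho'-Z\rho)(v-v_j)\Bigr|
 \le CM^{1/2}h^{-3/2-3\e}\|\nabla v\|_2 .
\]
Thus $Z^{-1}D(\rho'-Z\rho)\le CMh^{-6\e}$. Also $\int W\rho'=2\Tr W\gamma$, since
$\chi_0=1$ on the support of $W$.

The function $\sigma$ is concave, so Jensen's inequality for traces gives
$\Tr\sigma(\gamma')\ge\sum_\alpha\Tr\chi_\alpha^2\,\sigma(g_\alpha(H))$. Let
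$f_\alpha(t)=tg_\alpha(t)-\theta\sigma(g_\alpha(t))$. Then $f_0=f$ and
\[
 f_\pm(t)=f(t\mp h)\pm hg(t\mp h)\le f(t)+Ch^2|g'(t)| .
\]
With the identity $\chi H\chi=\frac12(\chi^2H+H\chi^2)+h^2|\nabla\chi|^2$ we obtain
\begin{align*}
 \Tr\bigl[H\gamma'-\theta\sigma(\gamma')\bigr]
 &\le\sum_\alpha\Tr\bigl[\chi_\alpha^2f_\alpha(H)
   +h^2|\nabla\chi_\alpha|^2g_\alpha(H)\bigr]\\
 &\le\Tr f(H)+CMh^{-1/2-3\e}.
\end{align*}

Finally, the Fourier coefficients of $w_+$ are non-negative. The exchange integral in
\eqref{eq:HF} is therefore an increasing function of the non-negative operator
$\gamma'$. Since $\gamma'\ge\chi_0\gamma\chi_0$ and $\mathcal X\le CM/h$,
\[
 \frac1Z\iint|\gamma'(x,y)|^2w_+(x-y)\ge(\min\chi_0)^4\,\mathcal X
 \ge\mathcal X-CMh^{-1/2-3\e}.
\]
All the errors are $O(M\cE)$, and the lemma follows from \eqref{eq:HF}.
\end{proof}

\appendix
\section{Appendix: The spectral function of hydrogen}\label{app:hyd}

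\begin{proof}[Proof of Lemma~\ref{lm:hyd}]
We measure lengths in units of $2h^2/z$ and energies in units of $z^2/4h^2$. The
operator becomes $-\Delta-2/r$, and we denote its spectral function by $e(r,E)$. It is
enough to show, for $E\le\min\{1,1/r\}$, that $e(r,E)\le Cr^{-3/2}$ and
\begin{equation}\label{eq:hyd1}
 \Bigl|e(r,E)-\frac{(E+2/r)_+^{3/2}}{6\pi^2}\Bigr|
 \le Cr^{-5/2}+Cr^{-3/2}\min\{1,E^2r^2\}.
\end{equation}
Since $e(r,1)$ is bounded, both claims are clear for $r\le r_0$, where $r_0$ is a large
constant. Let $r\ge r_0$. The first claim now follows from \eqref{eq:hyd1}. For $E=0$,
\eqref{eq:hyd1} is part of the asymptotic expansion of the density of all bound states
due to Heilmann and Lieb~\cite{HL}. For $E<-1/r$ it follows from $e(r,E)\le e(r,0)$.
There remains the case $|E|\le1/r$.

Let $u$ solve $u''=-(E+2/r)u$ with $u(0)=0$ and $u'(0)=1$. The spectral measure of this
half-line problem is
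\[
 d\varrho(E)=\sum_{j\ge1}\frac4{j^3}\,\delta_{-1/j^2}
 +\frac{2\cdot1_{\{E>0\}}\,dE}{1-e^{-2\pi/\sqrt E}} .
\]
It gives the mass $2|E|+O(|E|^{3/2})$ to the interval between $0$ and $E$. By a formula
of Hostler and Pratt~\cite{HP}, the Coulomb Green function in three dimensions equals
$(\partial_t-\partial_s)G_0(s,t)/(4\pi|x-y|)$. Here $G_0$ is the Green function on the
half-line and $s,t=\frac12(|x|+|y|\pm|x-y|)$. Passing to spectral measures and letting
$y\to x$ we find
\begin{equation}\label{eq:hyd2}
 d_Ee(r,E)=\frac{T(r)}{4\pi}\,d\varrho(E),\qquad T=u'^2+(E+2/r)u^2 .
\end{equation}

To estimate $T$ we use $m(s)=\pi s\,(J_1^2+Y_1^2)(\sqrt{8s})$, where $J_1$ and $Y_1$ are
Bessel functions. It is a sum of squares of solutions at $E=0$, and hence
$\frac12m'''+\frac4sm'-\frac2{s^2}m=0$. As $s\to0$ we have $m\to1/2\pi$, $m'=O(|\log s|)$
and $m''=O(1/s)$. For large $s$ we have $m=(s/2)^{1/2}+O(s^{-1/2})$, $m'=O(s^{-1/2})$ and
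$m''=O(s^{-3/2})$. A direct calculation shows that
\[
 I=mT-m'uu'+\tfrac12m''u^2\qquad\text{satisfies}\qquad
 I'=2Em'u^2,\quad I(0)=\frac1{2\pi}.
\]
Thus $I(r_0)=1/2\pi+O(|E|)$. For $r_0\le s\le r$ we have $E+2/s\ge1/s$, so that
$u^2\le sT$ and $|uu'|\le s^{1/2}T$. It follows that $I=mT(1+O(s^{-1/2}))$ and, if $r_0$
is large, that $|I'|\le C|E|I$. Gronwall's inequality gives
\[
 T(r)=\frac1{2\pi}\sqrt{\frac2r}\,\Bigl(1+O\bigl(r^{-1/2}+|E|r\bigr)\Bigr).
\]
We integrate \eqref{eq:hyd2} and obtain
\[
 e(r,E)-e(r,0)=\frac E{4\pi^2}\sqrt{\frac2r}+O\bigl(|E|r^{-1}+E^2r^{1/2}\bigr).
\]
By Taylor's formula the semiclassical term in \eqref{eq:hyd1} has the same increment, up
to $O(E^2r^{1/2})$. Since $2|E|r^{-1}\le r^{-5/2}+E^2r^{1/2}$, this proves
\eqref{eq:hyd1}.
\end{proof}

\section{Appendix: Localization of kernels}\label{app:loc}

\begin{proof}[Proof of Lemma~\ref{lm:loc}]
Let $R_i=(H_{v_i}-E)^{-1}$ with $\Im E\ne0$, and $u=R_1\delta_y$. Then $(H_{v_1}-E)u=0$
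outside $B(x_0,\ell)$. Consider shells centered at $x_0$ and contained in
$B(x_0,2\ell)\setminus B(x_0,\ell)$. Let $\Sigma$ be such a shell, of width at least
$c\ell$, and let $\Sigma'$ be another one, wider by $c\ell$ on both sides.

Take a smooth function $0\le\zeta\le1$ that vanishes on the ball enclosed by $\Sigma$,
equals $1$ beyond $\Sigma$, and satisfies $|\nabla\zeta|\le C/\ell$. The imaginary part of
$\la\zeta u,(H_{v_1}-E)u\ra=0$ gives
\[
 |\Im E|\int\zeta|u|^2\le Ch^2\ell^{-1}\|u\|_{L^2(\Sigma)}\|\nabla u\|_{L^2(\Sigma)} .
\]
Since $|v_1|\le C/\ell$ on $\Sigma'$ and $\ell\ge h^2$, Caccioppoli's inequality gives
\begin{equation}\label{eq:cacc}
 h\|\nabla u\|_{L^2(\Sigma)}\le C\ell^{-1/2}\la E\ra^{1/2}\|u\|_{L^2(\Sigma')} .
\end{equation}
We have $h\ell^{-3/2}\le Ch^{3\e/2}$. Therefore
\[
 \int\zeta|u|^2\le Cb^2\int_{\Sigma'}|u|^2,\qquad
 b^2=\frac{h^{3\e/2}\la E\ra}{|\Im E|}.
\]
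We iterate this estimate over $J$ successive shells with radii between $\ell$ and
$5\ell/4$. It follows that the $L^2$ norm of $u$ outside $B(x_0,5\ell/4)$ is at most
$C_Jb^J\|u\|_2$.

Let $\chi$ be a smooth cutoff that equals $1$ on $B(x_0,3\ell/2)$ and is supported in
$B(x_0,7\ell/4)$. Then $(H_{v_2}-E)\chi u=\delta_y-h^2[\Delta,\chi]u$. So on
$B(x_0,\ell)\times B(x_0,\ell)$ the difference of the resolvents has the continuous kernel
\[
 (R_2-R_1)(x,y)=h^2\bigl\la R_2^*\delta_x,[\Delta,\chi]u\bigr\ra .
\]
By \eqref{eq:crude} and \eqref{eq:cacc} it is bounded by
\begin{equation}\label{eq:resdiff}
 C_J\,h^{3\e J/4-C}\la E\ra^{1/2}\Bigl(\frac{\la E\ra}{|\Im E|}\Bigr)^{2+J/2},
\end{equation}
where the constant $C$ in the exponent does not depend on $J$.

By \eqref{eq:crude} we may cut off $G$ smoothly below $-Ch^{-2}$. It then has an almost
analytic extension $\widetilde G$ with
\[
 |\overline\partial\widetilde G(E)|\le C_J\Bigl(\frac{|\Im E|}{\la E\ra}\Bigr)^{2+J}
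 \la h^2E\ra^{-4},
\]
see \cite[Ch.~8]{DS}. We insert \eqref{eq:resdiff} into the Helffer-Sj\"ostrand formula
$G(H_{v_i})=\pi^{-1}\int\overline\partial\widetilde G(E)\,R_i\,d^2E$. Since $J$ is
arbitrary, the lemma follows.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Bach} V. Bach, Error bound for the Hartree-Fock energy of atoms and molecules,
Commun. Math. Phys. 147 (1992).
\bibitem{Balodis} P. Balodis, A proof of Scott's correction for matter, Commun. Math.
Phys. 249 (2004).
\bibitem{CDL} X.-H. Chen, A. P. Dempster, J. S. Liu, Weighted finite population sampling
to maximize entropy, Biometrika 81 (1994).
\bibitem{Darroch} J. N. Darroch, On the distribution of the number of successes in
independent trials, Ann. Math. Statist. 35 (1964).
\bibitem{DMTL} G. De Palma, M. Marvian, D. Trevisan, S. Lloyd, The quantum Wasserstein
distance of order 1, IEEE Trans. Inform. Theory 67 (2021).
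\bibitem{DS} M. Dimassi, J. Sj\"ostrand, \emph{Spectral Asymptotics in the Semi-Classical
Limit}, Cambridge University Press, 1999.
\bibitem{FdL} C. Fefferman, R. de la Llave, Relativistic stability of matter I, Rev. Mat.
Iberoamericana 2 (1986).
\bibitem{FS} C. Fefferman, L. A. Seco, On the Dirac and Schwinger corrections to the
ground-state energy of an atom, Adv. Math. 107 (1994).
\bibitem{FMT} R. P. Feynman, N. Metropolis, E. Teller, Equations of state of elements
based on the generalized Fermi-Thomas theory, Phys. Rev. 75 (1949).
\bibitem{FHSS} R. L. Frank, C. Hainzl, R. Seiringer, J. P. Solovej, Microscopic derivation
of Ginzburg-Landau theory, J. Amer. Math. Soc. 25 (2012).
\bibitem{GS} G. M. Graf, J. P. Solovej, A correlation estimate with applications to
quantum systems with Coulomb interactions, Rev. Math. Phys. 6 (1994).
\bibitem{HL} O. J. Heilmann, E. H. Lieb, Electron density near the nucleus of a large
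atom, Phys. Rev. A 52 (1995).
\bibitem{HP} L. Hostler, R. H. Pratt, Coulomb Green's function in closed form, Phys. Rev.
Lett. 10 (1963).
\bibitem{Hughes} W. Hughes, An atomic energy lower bound that agrees with Scott's
correction, Adv. Math. 79 (1990).
\bibitem{Ivrii} V. Ivrii, \emph{Microlocal Analysis, Sharp Spectral Asymptotics and
Applications I--V}, Springer, 2019.
\bibitem{IS} V. Ivrii, I. M. Sigal, Asymptotics of the ground state energies of large
Coulomb systems, Ann. of Math. 138 (1993).
\bibitem{Kalitkin} N. N. Kalitkin, The Thomas-Fermi model of the atom with quantum and
exchange corrections, Sov. Phys. JETP 11 (1960).
\bibitem{Kirzhnits} D. A. Kirzhnits, Quantum corrections to the Thomas-Fermi equation,
Sov. Phys. JETP 5 (1957).
\bibitem{KLS} D. A. Kirzhnits, Yu. E. Lozovik, G. V. Shpatakovskaya, Statistical model of
matter, Sov. Phys. Usp. 18 (1975).
\bibitem{LS} E. H. Lieb, B. Simon, The Thomas-Fermi theory of atoms, molecules and solids,
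Adv. Math. 23 (1977).
\bibitem{Marton} K. Marton, A simple proof of the blowing-up lemma, IEEE Trans. Inform.
Theory 32 (1986).
\bibitem{NT} H. Narnhofer, W. Thirring, Asymptotic exactness of finite temperature
Thomas-Fermi theory, Ann. Physics 134 (1981).
\bibitem{Robert} D. Robert, \emph{Autour de l'approximation semi-classique},
Birkh\"auser, 1987.
\bibitem{SG} E. Segev, D. Gazit, The leading correction to the Thomas-Fermi model at
finite temperature, arXiv:1412.2402.
\bibitem{Seiringer} R. Seiringer, A correlation estimate for quantum many-body systems at
positive temperature, Rev. Math. Phys. 18 (2006), arXiv:math-ph/0601051.
\bibitem{SW} H. Siedentop, R. Weikard, On the leading energy correction for the
statistical model of the atom: interacting case, Commun. Math. Phys. 112 (1987).
\bibitem{SS} J. P. Solovej, W. L. Spitzer, A new coherent states approach to semiclassics
which gives Scott's correction, Commun. Math. Phys. 241 (2003), arXiv:math-ph/0208044.
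\end{thebibliography}

\end{document}
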